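# Linear-Time Algorithms for Triconnectivity and Two-Vertex Cuts in Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We give deterministic linear-time algorithms for four problems about deleting two vertices from a directed graph. They test whether the graph is 3-vertex-connected, find the nearest double dominator of every vertex, build a constant-time oracle for single-source reachability under two vertex failures, and compute the 3-vertex-connected components. The fastest previous test was randomized and slower by a polylogarithmic factor. For the other three problems we know of no previous subquadratic method. Our algorithms use a vertex order to turn two-vertex cuts into closed sets of an auxiliary graph. That graph can have quadratically many arcs, but it can be searched in linear time.

## 1 Introduction

**Table 1.** Time bounds for a digraph with $n$ vertices and $m$ arcs. All new bounds are deterministic.

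| Problem | Previous bound | New bound |
|---|---|---|
| Triconnectivity | $\tilde O(m)$ Monte Carlo [7]; $O(mn)$ deterministic [9] | $O(m)$ |
| Double dominators | $O(mn)$, by one flow per vertex | $O(m)$ |
| Building a two-failure oracle | $O(mn)$ [6, 15] | $O(m)$ |
| 3-vertex-connected components | none below $mn$ known to us | $O(m)$ |

Hopcroft and Tarjan [19] showed in 1973 how to test an undirected graph for triconnectivity in linear time. For directed graphs, linear-time tests of $k$-vertex-connectivity have been known only for $k=1$ [25] and $k=2$ [12, 21]. We settle the case $k=3$, together with three related problems. (See Table 1.) Our model is a RAM with words of $\Theta(\log m)$ bits.

The results rest on three ideas. The first is to read cuts off a *low-high order* [16]. If a set of vertices has only two in-neighbors, one precedes the whole set in this order and the other follows it. A search that grows such a set can therefore absorb every in-neighbor except the smallest and the largest. This alone gives a short test for triconnectivity.

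The second is a fixed system of implications that describes all these sets at once. We show that the smallest such set containing a given vertex consists of the vertices reachable from it in an *implication graph*, whose adjacency lists are made of paths in two trees.

The third is to search this graph without listing its arcs. We cover each tree path by a constant number of shared pieces and handle the shortest pieces with bit vectors.

Section 2 defines the problems and discusses earlier work. Sections 3 and 4 develop the implication graph. Sections 5 through 8 solve the four problems, and Section 9 concludes. The triconnectivity test of Section 5 needs only Sections 3.1 and 3.2.

## 2 Problem Definitions and Previous Work

Throughout, $G$ is a loopless digraph with $m\ge n-1\ge1$. A *flowgraph* is a digraph with a root $r$ that reaches every vertex. Vertex $u$ *dominates* $v$ if every path from $r$ to $v$ contains $u$. Dominance is the ancestor relation of the *dominator tree* $D$. We write $d(v)$ for the parent of $v$ in $D$, and $D(v)$ for the set of descendants of $v$, including $v$.

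### 2.1 Triconnectivity

> **Triconnectivity:** Given $G$ with $n\ge4$, decide whether $G-Z$ is strongly connected for every set $Z$ of at most two vertices. If not, find such a $Z$.

Korhonen [22] tests $k$-vertex-connectivity of undirected graphs in linear time for every fixed $k$. For digraphs, Forster et al. [7] gave a Monte Carlo algorithm running in $\tilde O(k^2m)$ time, and Gabow's deterministic algorithm [9] takes $O(mn)$ time for fixed $k$. Saranurak and Yingchareonthawornchai [23] listed as open whether fixed $k$ admits even an almost-linear deterministic algorithm on digraphs.

### 2.2 Double Dominators

A *cut for* $v\ne r$ is a pair $Z$ of vertices, other than $v$ and $d(v)$, that meets every path from $d(v)$ to $v$. Let $R(v,Z)$ be the set of vertices that reach $v$ in $G-Z$. A cut $Z$ is *nearest* if $R(v,Z)\subseteq R(v,Z')$ for every cut $Z'$ for $v$.

> **Double Dominators:** Given a flowgraph, find for every $v\ne r$ its nearest cut, or report that it has no cut.

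Gupta [17] studied domination by sets of vertices. Teslenko and Dubrova [27] studied domination by pairs in acyclic circuits. Three augmenting-path searches solve the problem for a single vertex.

### 2.3 Reachability Under Two Failures

> **Two-Failure Oracle:** Preprocess a flowgraph to answer queries of the form "does $r$ reach $v$ in $G-\{z_1,z_2\}$?"

Choudhary [6] obtained $O(n)$ space and $O(1)$ query time, using path minima in two independent spanning trees. Her structure takes $O(mn)$ time to build; see [15]. Our queries also use path minima in two such trees. The improvement is in the preprocessing.

### 2.4 Components

Two vertices are *3-connected* if there are three internally vertex-disjoint paths from each to the other.

> **3-Vertex-Connected Components:** List the maximal sets of pairwise 3-connected vertices, and build a structure that tests any pair in $O(1)$ time.

Georgiadis, Italiano, Laura, and Parotsidis [14] solved the two-path version in linear time. The work closest to ours is the linear-time algorithm of Georgiadis, Italiano, and Kosinas [13] for 3-*edge*-connected components. It combines divergent spanning trees with Gabow's representation of edge cuts by closed sets [10]. Our implication graph is a vertex counterpart of that representation. Splitting vertices does not reduce our problem to theirs, since the split graph is not even 2-edge-connected.

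## 3 Tight Sets

### 3.1 Preliminaries

We use two standard properties of dominators.

- **(D1)** Every arc that enters $D(v)$ from outside ends at $v$.
- **(D2)** Some path from $r$ to $v$ meets $D(v)$ only at $v$. Vertex $v$ reaches each $x\in D(v)$ by a path inside $D(v)$, which can be chosen to avoid any one vertex that does not dominate $x$.

A flowgraph is *flat* if $d(v)=r$ for all $v\ne r$. We also use the following results.

- **(R1)** The dominator tree can be found in $O(m)$ time [1, 3].
- **(R2)** The non-root vertices of a flat flowgraph can be ordered in $O(m)$ time so that each has an arc from $r$, or arcs from both an earlier and a later vertex [16]. This is a *low-high order*.
- **(R3)** After linear preprocessing of a tree, nearest common ancestor (NCA) and level ancestor queries take $O(1)$ time [2, 18].
- **(R4)** Given a tree with its edges sorted by weight, its Kruskal tree can be built in linear time [3, 28]. Applying this to the decreasing order, one NCA query gives the minimum weight on any path.
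- **(R5)** Call two vertices *resilient* if they are strongly connected and remain so after the deletion of any other vertex. The maximal sets of pairwise resilient vertices, called *blocks*, can be found in linear time. The incidence graph of vertices and blocks is a forest [14].

For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ that have an arc into $X$. The function $|N(\cdot)|$ is submodular.

### 3.2 Corners

In the rest of this section and in Section 4, $F$ is a flat flowgraph with $m$ arcs, without parallel arcs or arcs into its root. Number its non-root vertices $1,\dots,k$ in low-high order and call them *inner*. Replace the root by two *terminals* $0$ and $k+1$, each with a copy of every arc leaving the root.

For inner $v$, let $\mathrm{lo}(v)$ and $\mathrm{hi}(v)$ be its smallest and largest in-neighbors. By (R2),
$$\mathrm{lo}(v)<v<\mathrm{hi}(v).$$
The other in-neighbors of $v$ are *middle*; they are inner. The parent functions $\mathrm{lo}$ and $\mathrm{hi}$ define the *low tree*, rooted at $0$, and the *high tree*, rooted at $k+1$. The *low path* and *high path* of $v$ lead from $v$ up to these roots.

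For a nonempty set $X$ of inner vertices, define its *corners*
$$\mathrm{lo}(X)=\min_{v\in X}\mathrm{lo}(v),\qquad \mathrm{hi}(X)=\max_{v\in X}\mathrm{hi}(v).$$
The first precedes all of $X$ and the second follows all of $X$, so both are in $N(X)$. (This is the one-dimensional case of the convexity property of rubber-band embeddings [5].)

Call $X$ *tight* if $|N(X)|=2$, and *proper* if its corners are inner. If $X$ contains an out-neighbor of the root, its corners are the two terminals. The proper tight sets are thus exactly the nonempty sets that are cut off from the root by their two in-neighbors. The set of all inner vertices is tight.

**Lemma 3.1.** *Let $X$ be tight.*

(a) *The low path of any $v\in X$ stays in $X$ until it reaches $\mathrm{lo}(X)$. The same holds for the high path and $\mathrm{hi}(X)$.*

(b) *If $C\subseteq X$, $w$ has an arc into $C$, and $\mathrm{lo}(C)<w<\mathrm{hi}(C)$, then $w\in X$.*

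(c) *If a tight set $Y$ meets $X$, then $X\cap Y$ and $X\cup Y$ are tight.*

**Proof.** For (a), the first vertex outside $X$ on the low path is a corner smaller than $v$. For (b), $w$ lies strictly between the corners of $X$, so it is not in $N(X)$. For (c), submodularity gives $|N(X\cap Y)|+|N(X\cup Y)|\le4$, and each term is at least two. ∎

By (c), every nonempty set $S$ of inner vertices has a smallest tight superset, its *closure* $\mathrm{cl}(S)$.

### 3.3 The Implication Graph

An *inner arc* is an arc whose ends are both inner. Given one with ends $x$ and $y$, take the path between $x$ and $y$ in each of the two trees, and remove its NCA unless that is $x$ or $y$. At most four paths remain, the *legs* of the arc. Each consists of inner vertices and leads from $x$ or $y$ up to an ancestor.

The *implication graph* $I$ has a node for each inner vertex and each inner arc. We regard a node as a set of one or two vertices.

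- A vertex $v$ points to every arc $(w,v)$ with $w$ middle.
- An inner arc points to its two ends and to every tree arc on its legs.

**Lemma 3.2.** *For every node $p$, the set $S$ of vertices reachable from $p$ in $I$ is $\mathrm{cl}(p)$.*

**Proof.** Let $X$ be tight. If $v\in X$, its middle in-neighbors are in $X$ by Lemma 3.1(b). If $x,y\in X$, their low paths both stay in $X$ until they reach $\mathrm{lo}(X)$. Hence the low-tree path between them lies in $X$, except possibly for the NCA. The same holds in the high tree. Thus the successors of a node contained in $X$ are contained in $X$, and $S\subseteq\mathrm{cl}(p)$.

Since $p\subseteq S$, it remains to show that $S$ is tight. Let $H$ be the undirected graph on $S$ whose edges are the inner arcs reachable from $p$. Every successor of a reachable node lies in the same component of $H$ as that node, because each leg contains an end of its arc. So $H$ is connected.

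For $v\in S$, let $f(v)$ be the first vertex outside $S$ on the low path of $v$. If $xy$ is an edge of $H$, the low paths of $x$ and $y$ stay in $S$ until they meet, so $f(x)=f(y)$. Therefore $f$ is constant. Only one vertex outside $S$ can then equal $\mathrm{lo}(v)$ for some $v\in S$, and likewise for $\mathrm{hi}$. All middle in-neighbors of vertices of $S$ are in $S$. Thus $|N(S)|=2$. ∎

## 4 Searching the Implication Graph

### 4.1 Representing the Legs

Graph $I$ has $O(m)$ nodes and $O(m)$ legs, and (R3) gives the ends of the legs. To avoid storing an arc for every element of a leg, we add *path nodes*. Each stands for a tree path and leads to exactly the elements of that path. Decompositions of this kind go back to Chazelle [4]. We use microtrees [11], in the bottom-level form of Buchsbaum et al. [3].

Regard the inner arcs of the low tree as the *elements* of a rooted forest, each a child of the arc above it, and do the same for the high tree. A leg with at least one arc is then a vertical path of elements. Consider one tree of these forests, with $s$ elements, and let $g=\max\{1,\lceil\log s\rceil\}$.

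The *microtrees* are the maximal complete subtrees with at most $g$ elements. The remaining elements form the *core*, which has at most $s/g$ leaves. Cut the core just below each element with two or more children in the core. Cut the resulting chains into *segments* of $g$ elements, allowing one shorter segment per chain. There are $O(s/g)$ segments. They form a tree in which each hangs from the bottom of its parent. A *piece* is a microtree or a segment.

Create path nodes for the following paths.

- For each element $x$, the *up path* from $x$ to the top of its piece. It points to $x$ and, unless $x$ is the top, to the up path of the parent of $x$.
- For each $x$ in a segment, the *down path* from $x$ to the bottom of the segment, represented symmetrically.
- For each segment and each $i$, the *jump* consisting of it and the next $2^i-1$ segments above it, if they exist. A jump points to its two halves, or to an up path if $i=0$.

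This takes $O(s+(s/g)\log s)=O(s)$ nodes and arcs.

Call a path *short* if it lies in one piece. A vertical path that is not short meets the microtrees in at most one up path. Its remainder is either short or consists of an up path, a possibly empty run of whole segments, and a down path. A nonempty run is the union of two jumps, found by a level ancestor query. Each leg is thus the union of $O(1)$ of the paths above and at most one short path.

Apply the construction once more, to each piece and the short paths in it. The paths that are short in this second round lie in pieces of at most $h=O(\log\log m)$ elements. Call them *local*, remove duplicates by radix sort, and give each a path node. We do not store the arcs from a local path to its elements.

Instead, number the elements of each second-round piece from $0$. Give the local path with bottom $z$ and top $y$ the bit position $hz+y$. For each element $x$, compute
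$$A(x)=\sum_y2^y,\qquad B(x)=\sum_z2^{hz},$$
where $y$ and $z$ range over the ancestors and descendants of $x$ in its piece, including $x$. The elements of the path from $z$ to $y$ are the bits of $A(z)-A(y)+2^y$. The positions of all possible local paths through $x$ are the bits of $A(x)B(x)$.

A search marks the nodes it visits. Each piece keeps one word for its unmarked elements and one for its unmarked local paths. Its local path nodes are stored in an array ordered by bit position. Tables of size $2^{h^2}=O(m)$ give the lowest set bit of a word and the number of set bits. The latter converts a position to an array index. So in $O(1)$ time we can mark a node, unmark it, or find an unmarked successor or predecessor along an unstored arc. We have shown:

**Lemma 4.1.** *In $O(m)$ time we can build a graph with $O(m)$ nodes and $O(m)$ stored arcs that has the same reachability as $I$ among the nodes of $I$. A forward or backward depth-first search through its unmarked nodes takes time linear in the number of nodes visited and their stored arcs.*

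### 4.2 Computing with Closures

**Theorem 4.2.** *Each of the following takes $O(m)$ time.*

(a) *Given the inner vertices sorted by a key, find the minimum key in $\mathrm{cl}(p)$ for every node $p$ of $I$.*

(b) *Group the inner vertices by equality of their closures.*

(c) *For every inner $v$ and every inner corner $u$ of $\mathrm{cl}(v)$, decide whether $v\in\mathrm{cl}(u)$.*

**Proof.** For (a), take the vertices in increasing order of key. From each unmarked one, search backward, assigning its key to the nodes newly marked. Each node receives the least key it can reach, and Lemma 3.2 applies.

For (b), find the strong components by the two-search algorithm [24]. This also gives a topological order of them.

For (c), we treat low corners; high corners are symmetric. For each node $q$, including path nodes, let $\lambda(q)$ be the least value of $\mathrm{lo}$ reachable from $q$, computed as in (a). It never decreases along an arc. List the vertices by decreasing $\lambda$, breaking ties in reverse topological order. Then $u$ precedes $u'$ whenever $\mathrm{cl}(u)\subsetneq\mathrm{cl}(u')$.

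Let $\mathrm{first}(v)$ be the earliest listed $w$ with $\lambda(w)<\lambda(v)$ and $v\in\mathrm{cl}(w)$, if there is one. To compute it, clear all marks and search forward from each vertex in list order. When the search from $w$ marks a vertex $v$ with $\lambda(v)>\lambda(w)$, set $\mathrm{first}(v)=w$. After the last search from a vertex with a given value of $\lambda$, unmark the nodes having that value.

Between searches, the marked set is closed under successors. Each search therefore finds every unmarked node reachable from its start, so the assignments are correct. A node is marked at most twice, so the time is $O(m)$.

Now let $u=\lambda(v)$ be inner. We claim that $v\in\mathrm{cl}(u)$ if and only if $\mathrm{first}(v)$ exists and has the same closure as $u$. Sufficiency is immediate. Conversely, suppose $v\in\mathrm{cl}(u)$. Since $\lambda(u)<u=\lambda(v)$, the vertex $w=\mathrm{first}(v)$ exists and is listed no later than $u$. By Lemma 3.1(a), the low path of $v$ passes through $u$ and stays in $\mathrm{cl}(w)$ until it reaches $\lambda(w)<u$. Hence $u\in\mathrm{cl}(w)$, and $\mathrm{cl}(u)\subseteq\mathrm{cl}(w)$. The list order rules out strict containment. ∎

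## 5 Triconnectivity

We first show how to find a proper tight set in a flat flowgraph, if one exists. Say that $v$ *forces* $w$ if every proper tight set containing $v$ contains $w$. Call $v$ *free* if it is in no proper tight set. Out-neighbors of the root are free, and so is any vertex that forces a free vertex.

The algorithm is patterned on path-based search for strong components [8]. It marks vertices known to be free, starting with the out-neighbors of the root. It keeps a stack of disjoint *groups* of unmarked vertices. A group $C$ stores its corners and a list $L(C)$. To *push* $v$, put $\{v\}$ on the stack with the list of its middle in-neighbors.

Repeat the following step. If the stack is empty, push an unmarked inner vertex; if there is none, report that no proper tight set exists. Otherwise let $C$ be the top group. If $L(C)$ is empty, return $C$. If not, remove a vertex $w$ from $L(C)$ and apply one of three cases.

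- **Case 1:** $w$ is marked. Mark every vertex on the stack, and empty the stack.
- **Case 2:** $w$ is unmarked and not on the stack. Push $w$.
- **Case 3:** $w$ is on the stack. Merge the top two groups until $w$ is in the top group. To merge, compute the new corners, catenate the lists, and append each old corner that lies strictly between the new ones.

The following invariants hold.

1. The vertices of a group force one another and those of the next group up.
2. Every $w\in L(C)$ has an arc into $C$ and lies strictly between the corners of $C$.
3. Every vertex of $N(C)$ is a corner of $C$, is in $L(C)$, or is in the next group up.

Invariants 2 and 3 follow from the list updates. By Invariant 2 and Lemma 3.1(b), the vertices of $C$ force the removed vertex $w$. This justifies the marks in Case 1 and preserves Invariant 1 in Cases 2 and 3. A returned group is tight by Invariant 3, and proper because it contains no out-neighbor of the root.

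Each vertex is pushed at most once, and each merge adds at most two list entries. A vertex on the stack is in the top group exactly when it was pushed no earlier than the first vertex of that group. The running time is therefore $O(m)$.

**Theorem 5.1.** *Triconnectivity of a digraph can be tested in $O(m)$ time, and a separating set of at most two vertices found if there is one.*

**Proof.** Choose any root $r$. If $r\notin Z$, then $G-Z$ is strongly connected exactly when $r$ reaches all its vertices both in it and in its reverse. The set $X$ of vertices that $r$ fails to reach has $N(X)\subseteq Z$. To cover these sets $Z$, check that $G$ and its reverse are flat flowgraphs without proper tight sets.

To cover the sets containing $r$, choose $r'\ne r$. Check that $G-\{r,r'\}$ is strongly connected, and that $G-r$ and its reverse are flat flowgraphs with root $r'$. Any failed check exhibits a separating set. ∎

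## 6 Double Dominators

### 6.1 Derived Graphs

Let $G$ be any flowgraph and $d$ a non-leaf of $D$. For $x\in D(d)-d$, let $\hat x$ be the child of $d$ that dominates $x$, and let $\hat d=d$.

The *derived graph* $F_d$ [16, 26] has $d$ and its children as vertices. It has an arc $(\hat x,y)$ whenever $G$ has an arc $(x,y)$ with $y$ a child of $d$ and $\hat x\ne y$. By (D1) and (D2), paths inside $D(d)$ that do not enter $d$ project to $F_d$, and paths of $F_d$ lift to $G$. No child of $d$ dominates another, so $F_d$ is flat with root $d$. All the derived graphs can be built in $O(m)$ total time.

A corner in $F_d$ stands for a whole subtree of $D$, and a vertex deep in that subtree may suffice for a cut. For a proper tight set $X$, let $\mathrm{lo}^*(X)$ be the NCA in $D$ of the tails of all arcs of $G$ from $D(\mathrm{lo}(X))$ to $X$. Define $\mathrm{hi}^*(X)$ similarly.

Let $v$ be a child of $d$. By (D1), the interior of a simple path from $d$ to $v$ lies in
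$$W(v)=D(d)-d-D(v).$$
No single vertex of $W(v)$ is on all such paths. Hence every cut for $v$ is contained in $W(v)$.

**Lemma 6.1.** *Let $Z=\{z_1,z_2\}\subseteq W(v)$, with $\hat z_1\le\hat z_2$. Then $Z$ is a cut for $v$ if and only if $F_d$ has a proper tight set $X\ni v$ such that $z_1$ dominates $\mathrm{lo}^*(X)$ and $z_2$ dominates $\mathrm{hi}^*(X)$. In this case $Z$ also meets every path to $v$ from a child of $d$ outside $X$.*

We call such an $X$ a *witness*. Its corners are $\hat z_1$ and $\hat z_2$.

**Proof.** Let $X$ be a witness. Consider a path to $v$ from $d$ or from a child of $d$ outside $X$. Let $x$ be the predecessor of its first vertex in $X$. By (D1), $\hat x\notin X$, so $\hat x$ is a corner. Hence $x\in D(z_i)$ for some $i$, and the path contains $z_i$ by (D1).

Conversely, let $Z$ be a cut. Let $X$ consist of the children of $d$, other than $\hat z_1$ and $\hat z_2$, that $d$ does not reach in $G-Z$. Then $v\in X$. By (D2), $d$ reaches in $G-Z$ every $x$ with $\hat x\notin X\cup\{\hat z_1,\hat z_2\}$. No such $x$ has an arc into $X$. So $X$ is tight, with distinct corners $\hat z_1$ and $\hat z_2$.

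Some simple path from $d$ to $\hat z_1$ avoids $\hat z_2$, and hence all of $D(\hat z_2)$. By (D2), $d$ then reaches every vertex of $D(\hat z_1)-D(z_1)$ in $G-Z$. Thus all arcs from $D(\hat z_1)$ to $X$ start in $D(z_1)$, and $z_1$ dominates $\mathrm{lo}^*(X)$. The argument for $z_2$ is the same. ∎

### 6.2 Nearest Cuts

By Lemma 6.1, $v$ has a cut exactly when $\mathrm{cl}(v)$ is proper. In that case
$$\mathrm{near}(v)=\{\mathrm{lo}^*(\mathrm{cl}(v)),\ \mathrm{hi}^*(\mathrm{cl}(v))\}$$
is a cut. Write $R(v)$ for $R(v,\mathrm{near}(v))$.

**Lemma 6.2.** *Suppose $v$ has a cut.*

(a) *The children of $d$ in $R(v)$ are exactly the vertices of $\mathrm{cl}(v)$.*

(b) *For every cut $Z$ for $v$, we have $R(v)\subseteq R(v,Z)$ and $\mathrm{near}(v)\subseteq R(v,Z)\cup Z$.*

(c) *A child of $v$ is in $R(v)$ exactly when it reaches, inside $D(v)-v$, the tail of an arc into $\mathrm{cl}(v)$.*

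**Proof.** Let $X=\mathrm{cl}(v)$. The vertices that reach $v$ in $F_d[X]$ form a tight set, so they are all of $X$. A witness for any cut $Z$ contains $X$, so $Z$ misses $D(y)$ for every $y\in X$. Lifting paths gives $X\subseteq R(v,Z)$. Taking $Z=\mathrm{near}(v)$ and using the last statement of Lemma 6.1 proves (a).

Let $s\in R(v)-X$. Take a path from $s$ to $v$ avoiding $\mathrm{near}(v)$, and let $P$ be its part before the first vertex in $X$. Then $P$ contains neither $d$ nor, by (a), a child of $d$. By (D1), $P$ lies in $D(y)-y$ for one child $y$, which is in $X$ or is a corner of $X$. This gives necessity in (c). Sufficiency holds because $\mathrm{near}(v)$ misses $D(v)$.

If $y\in X$, then $P$ avoids $Z$. If $y=\mathrm{lo}(X)$, then $P$ ends in $D(\mathrm{lo}^*(X))$ and avoids $\mathrm{lo}^*(X)$, so it consists of proper descendants of that vertex. By Lemma 6.1, a vertex of $Z$ in $D(y)$ dominates the tails of all arcs from $D(y)$ to $X$, so it is an ancestor of $\mathrm{lo}^*(X)$. Again $P$ avoids $Z$. The case $y=\mathrm{hi}(X)$ is symmetric. Hence $R(v)\subseteq R(v,Z)$.

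Finally, each vertex of $\mathrm{near}(v)$ has an arc into $R(v)$, since otherwise the other would separate $v$ from $d$ by itself. It therefore lies in $R(v,Z)\cup Z$. ∎

To compute these cuts, number $D$ in preorder. For each inner vertex $y$ of $F_d$, let $p$ and $p'$ be the least and greatest numbers of a tail of an arc from $D(\mathrm{lo}(y))$ to $y$. Take both to be zero if $\mathrm{lo}(y)$ is a terminal. Give $y$ the lexicographic keys $(\mathrm{lo}(y),p)$ and $(\mathrm{lo}(y),-p')$, and two analogous keys beginning with $-\mathrm{hi}(y)$.

The *signature* of a set consists of the minima of these four keys over the set. The signature of a proper tight set $X$ gives its corners and the extreme tails under each corner. Two NCA queries then give $\mathrm{lo}^*(X)$ and $\mathrm{hi}^*(X)$.

Radix sort the keys of all derived graphs together and apply Theorem 4.2(a). This gives the signature of the closure of every inner vertex and inner arc. Thus we obtain:

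**Theorem 6.3.** *The nearest cuts of all vertices of a flowgraph can be found in $O(m)$ time.*

In particular, we can find all vertices that have three internally disjoint paths from $r$. After subdividing the arcs leaving $r$, they are the original vertices $v$ that have $d(v)=r$ and no cut.

## 7 Reachability Under Two Failures

The oracle stores $D$ and the low and high trees of every derived graph, preprocessed by (R3). With each inner vertex and each inner tree arc it stores the signature of its closure. It preprocesses the trees by (R4) for each of the four keys. This takes $O(n)$ space.

Consider a query $(v,z_1,z_2)$. If either $z_i$ dominates $v$, then $v$ is unreachable. Otherwise, $v$ is reachable exactly when each vertex on its path in $D$ still reaches the next one. So $v$ is unreachable exactly when $Z=\{z_1,z_2\}$ is a cut for some ancestor $c$ of $v$, possibly $v$ itself.

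This requires $Z\subseteq W(c)$. The only candidate is therefore the child $c$, toward $v$, of the NCA $d$ of $z_1$ and $v$. If there is no such child, or $Z\not\subseteq W(c)$, answer "reachable."

Assume $\hat z_1\le\hat z_2$ in $F_d$. By Lemma 3.1(a), a witness can exist only if $\hat z_1$ is on the low path of $c$ and $\hat z_2$ is on its high path. If either test fails, answer "reachable." Otherwise let $Y$ consist of the vertices on these two paths from $c$ up to, but excluding, $\hat z_1$ and $\hat z_2$. Answer "unreachable" exactly when $\mathrm{cl}(Y)$ is a witness.

**Theorem 7.1.** *A two-failure reachability oracle with $O(n)$ space and $O(1)$ query time can be built in $O(m)$ time.*

**Proof.** Any witness $X$ contains $Y$ by Lemma 3.1(a), and so contains $\mathrm{cl}(Y)$. The set $Y$ includes a low-tree child of $\hat z_1$ and a high-tree child of $\hat z_2$. Hence $\mathrm{cl}(Y)$ has the same corners as $X$. Its entering arcs from their subtrees are among those of $X$, so it too is a witness. By Lemma 6.1, the answer is correct.

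By Lemma 3.1(c), $\mathrm{cl}(Y)$ is the union of $\mathrm{cl}(c)$ and the closures of the tree arcs along the two paths forming $Y$. At most eight path-minimum queries therefore give its signature, which determines whether it is a witness. ∎

## 8 Components

Call $u$ and $v$ *inseparable* if they are strongly connected in $G-Z$ for every set $Z$ of at most two other vertices. Subdivide every arc. By Menger's theorem, two original vertices are 3-connected exactly when they are inseparable in the new graph. We treat each strong component separately, so assume $G$ is strongly connected, and choose a root $r$.

Inseparability is not transitive, but it has a compact description. A *near-partition* is a symmetric relation given by a partition into *classes* and a list of $O(1)$ *partners* for each vertex. Two vertices are related if they share a class or one lists the other.

The intersection of two near-partitions is a near-partition, and it can be computed in linear time. Intersect the classes by radix sort, and retain the listed pairs that belong to both relations.

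### 8.1 Rooted Separators

A set $Z$ of at most two vertices other than $s$ and $t$ is a *rooted separator* of $(s,t)$ if $G-Z$ has no path to $t$ from $s$ or from $r$. We allow $r\in Z$.

Suppose $Z$ meets every path from $s$ to $t$. Then it is a rooted separator of $(s,t)$ in $G$ or of $(t,s)$ in the reverse graph, since otherwise $s$ would reach $t$ through $r$.

Consider the following conditions on a pair $\{u,v\}$.

- **(A)** The vertices are siblings in $D$, or one is the parent of the other.
- **(B)** If neither is $r$, they are resilient in $G[D(d)-d]$, where $d$ is the parent of the shallower one.
- **(C)** For each ordering $(s,t)$ of the pair with $t\ne r$, either $t$ has no cut or $s\in R(t)\cup\mathrm{near}(t)$.

**Lemma 8.1.** *An inseparable pair satisfies (A)–(C). A pair that satisfies (A)–(C) has no rooted separator in either order.*

**Proof.** Suppose the pair is inseparable. By (D1), $s\in D(d(t))$ for each ordering with $t\ne r$, which gives (A). The two vertices remain strongly connected after deleting $d$ and at most one other vertex. Paths between them that avoid $d$ stay in $D(d)$, which gives (B). If (C) failed, $\mathrm{near}(t)$ would separate them.

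Now assume (A)–(C), and let $Z$ be a rooted separator of $(s,t)$. Then $t\ne r$; let $d=d(t)$. If $s=d$, then $Z$ is a cut for $t$. This contradicts (C), because $d\notin R(t)\cup\mathrm{near}(t)$.

So $s$ is a sibling or a child of $t$. By (B), $Z$ must have two vertices in $D(d)-d$. By (D2), $r$ reaches $d$ in $G-Z$, so $Z$ is a cut for $t$. Condition (C) and Lemma 6.2(b) now give $s\in R(t,Z)\cup Z$, a contradiction. ∎

Hence a pair is inseparable exactly when it satisfies (A)–(C) both in $G$ and in its reverse.

### 8.2 Computing the Relation

**Lemma 8.2.** *The pairs satisfying (A) and (B) form a near-partition computable in $O(m)$ time.*

**Proof.** We use truncated graphs like the auxiliary graphs of [14]. Form $G_d$ from $G[D(d)-d]$ by contracting $D(y)$ into $y$ for each $y$ three levels below $d$. By (D1), the head of an arc that survives is at most three levels below $d$. Each arc thus appears in at most three of these graphs, and (R3) builds them all in $O(m)$ time.

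Let $u$ and $v$ be at most two levels below $d$. By (D1) and (D2), reachability between them is the same in $G_d$ as in $G[D(d)-d]$, even after deleting another vertex of $G_d$. A path between them that avoids a contracted vertex $y$ avoids all of $D(y)$, so deeper vertices need not be considered. Thus resilience of $u$ and $v$ is the same in both graphs.

Apply (R5) to $G_d$, and root each tree of the incidence forest at a vertex. Two vertices are resilient exactly when they have the same parent block, or one is the parent of the other's parent block.

Group the children of $d$ by parent block, leaving roots as singletons. Each child lists the parent of its parent block, if that vertex is also a child of $d$. Each grandchild of $d$ lists its parent in $D$ if the two are resilient. Each child of $r$ lists $r$. ∎

**Lemma 8.3.** *The pairs satisfying (A) and (C) form a near-partition computable in $O(m)$ time.*

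**Proof.** For each $d$, put the children that have no cut in one class. Group the other children by equality of closures, using Theorem 4.2(b). Pairs within a class satisfy (C) by Lemma 6.2(a).

Let $u$ and $v$ be siblings in different classes that satisfy (C). We claim that one belongs to the nearest cut of the other. Suppose not. At least one of them, say $v$, has a cut, so $u\in\mathrm{cl}(v)$ by (C). Then $\mathrm{cl}(u)$ is proper, and (C) gives $v\in\mathrm{cl}(u)$. The closures are equal, a contradiction.

So for each $v$ we need only test the siblings $u\in\mathrm{near}(v)$. Such a pair satisfies (C) exactly when $u$ has no cut, $v\in\mathrm{near}(u)$, or $v\in\mathrm{cl}(u)$. Since $u$ is a corner of $\mathrm{cl}(v)$, Theorem 4.2(c) decides the last condition.

It remains to test the pairs with $u=d(v)$. Here (C) says that $v$ has no cut, and that $v\in R(u)$ if $u\ne r$ has a cut. We decide the second requirement by Lemma 6.2(c).

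Consider an arc from $D(u)-u$ to a child $y$ of $d(u)$. We can tell in constant time whether $y\in\mathrm{cl}(u)$. This is trivial if $y=u$. Otherwise $(u,y)$ is an arc of $F_{d(u)}$, so $u$ is in $\mathrm{cl}(y)$ or is one of its corners. If $u$ is a corner, use Theorem 4.2(c). If not, $y\in\mathrm{cl}(u)$ exactly when the two closures are equal.

Mark each child of $u$ whose subtree contains the tail of an arc into $\mathrm{cl}(u)$. The children in $R(u)$ are those that reach a marked child in $F_u-u$, and one backward search finds them. Over all $u$, each arc of $G$ is considered $O(1)$ times. ∎

Intersect these two near-partitions with those of the reverse graph, and restrict the result to the original vertices. This represents 3-connectivity in $O(n)$ space.

### 8.3 Listing the Components

The components are the maximal cliques of this relation. We use one further property: two vertices related to the same three other vertices are related to each other. Indeed, one of the three survives any two deletions.

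Split each class of size two into singletons that list each other. Let $P$ be the graph of related pairs in different classes, and let $c$ bound the list lengths. Every subgraph of $P$ has a vertex of degree at most $2c$. We can therefore order the vertices, in linear time, so that each has at most $2c$ later neighbors in $P$. Radix sort the edges of $P$ to find the neighbors of each vertex in each class.

For a class $K$ with $|K|\ge3$, let $K^+$ consist of $K$ and all vertices with at least three neighbors in $K$. By the property above, $K^+$ is a clique. It contains every clique with three vertices in $K$, so it is a component. These sets have total size $O(n)$.

Such a component may arise from several classes. If $K$ is the class with most members in it, each of its vertices has at least $|K^+-K|$ neighbors in $P[K^+]$, so $|K^+-K|\le2c$. Keep only the sets $K^+$ that satisfy this bound.

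Any other component $Q$ has at most two vertices in each class. Let $v$ be its first vertex. The rest of $Q$ consists of later neighbors of $v$ and at most one other vertex $v'$ of the class $K$ of $v$. If $v'$ exists, some $x\in Q$ lies outside $K^+$. This $x$ is a later neighbor of $v$ whose only neighbors in $K$ are $v$ and $v'$.

Thus $Q$ lies in a set of at most $4c+1$ vertices determined by $v$. Enumerating the cliques in these sets gives $O(n)$ *candidates* of constant size.

A candidate is non-maximal or redundant if it lies in a larger candidate or in a kept set $K^+$. If the candidate meets $K$, test the latter directly. For the remaining cases, list all proper subsets of candidates and all subsets of the kept sets $K^+-K$. Radix sort these $O(n)$ constant-size sets with the candidates, and discard the candidates that match. Output the surviving candidates and the kept sets $K^+$, removing duplicates by one more sort. Combining the parts, we obtain:

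**Theorem 8.4.** *The 3-vertex-connected components of a digraph have total size $O(n)$ and can be listed in $O(m)$ time. Within the same time one can build an $O(n)$-space structure that tests in $O(1)$ time whether two vertices are 3-connected.*

## 9 Concluding Remarks

We have solved four problems on two-vertex cuts in digraphs in optimal time. In each, a low-high order identifies the two boundary vertices of a tight set as its extreme in-neighbors, and graph searches do the rest.

We have not obtained a linear-time test for $k$-vertex-connectivity with $k\ge4$. Extending Lemma 3.2 directly would require three independent spanning trees, and Huck [20] showed that these need not exist in a digraph of the corresponding connectivity. We also do not know whether Theorem 4.2 can be achieved on a pointer machine.
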